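\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\O{\mathcal{O}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\U{\mathbf{U}}
\def\P{\mathbf{P}}
\def\Ga{\mathbf{G}_a}
\def\Gm{\mathbf{G}_m}
\def\GmQ{\mathbf{G}_{m,\mathbf{Q}}}
\def\Gb{\overline{\mathbf{G}}_m}
\def\Gh{\widehat{\mathbf{G}}_m}
\def\et{\mathrm{\acute{e}t}}
\def\dR{\mathrm{dR}}
\def\Hom{\mathrm{Hom}}
\def\iHom{\underline{\mathrm{Hom}}}
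\def\Spa{\mathrm{Spa}}
\def\Lie{\mathrm{Lie}}
\def\BC{\mathrm{BC}}
\def\Alb{\mathrm{Alb}}
\def\NS{\mathrm{NS}}

\begin{document}

\title{Higher Picard functors of rigid spaces and the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid space over $\mathbf{C}_p$, defined over a finite extension of $\Q_p$. For $n\geq 2$ the sheaf $R^n\pi_*\Gm$, for instance the analytic Brauer functor, is in general not representable. We prove that it is always a disjoint union of quotients of a smooth rigid group by a countable subgroup, as in complex geometry. This group covers an extension of an abeloid variety by a linear group, which we construct by modifying a vector bundle on the Fargues--Fontaine curve.

\medskip
\noindent\textsc{R\'esum\'e.} Nous montrons que les images directes sup\'erieures de $\Gm$ sur un espace rigide propre et lisse, d\'efini sur une extension finie de $\Q_p$, sont g\'eom\'etriquement r\'eunions disjointes de quotients d'un groupe rigide lisse par un sous-groupe d\'enombrable. Ce groupe s'obtient en modifiant un fibr\'e sur la courbe de Fargues--Fontaine.
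\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a compact complex manifold $X$, the exponential sequence describes the cohomology of $\O^\times$ in every degree: $H^n(X,\O^\times)$ is an extension of a countable group by the quotient of $H^n(X,\O)$ by the image of $H^n(X,\Z)$. For $n=1$ this quotient is the Picard variety. For $n=2$ it is the identity component of the analytic Brauer group. It is then usually not Hausdorff, but it is still the quotient of a Lie group by a countable subgroup, so one can do analytic geometry with it.

Now let $K$ be a finite extension of $\Q_p$, let $C$ be its completed algebraic closure, and let $\pi:X\to\Spa(C)$ be the base change of a smooth proper rigid space over $K$. Let $\tau$ be the \'etale topology or the $v$-topology. Following Heuer \cite{HeuPic} and Gerth \cite{Gerth}, consider the \emph{higher Picard functors}
\[ \P^n_\tau=R^n\pi_{\tau*}\Gm, \]
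that is, the $\tau$-sheaves attached to $S\mapsto H^n_\tau(X\times S,\Gm)$ on perfectoid spaces over $C$. Both are $v$-sheaves.

The case $n=1$ has been much studied. Hartl and L\"utkebohmert \cite{HL} proved representability when $X$ has strictly semistable reduction; see \cite{Warner} and the introduction of \cite{HeuPic} for later work. Much less is known for $n\geq 2$. In algebraic geometry, Artin and Mazur \cite{AM} studied the formal completion of $R^n\pi_*\Gm$ at the origin. In rigid geometry, Gerth proved that one obtains a rigid group if $\Gm$ is replaced by its open subgroup $\Gh=1+\O^{\circ\circ}$. He also showed that $\P^2_\tau$ itself need not be representable by a smooth rigid group.

This leaves open what kind of object $\P^n_\tau$ is, and in particular whether it is a diamond. The difficulty lies in the quotient $\Gm/\Gh$, which the logarithm does not see. Its cohomology involves tori and abelian varieties over the residue field. The $v$-sheaves they define are far from analytic: a morphism from a connected rigid space to one of them can vanish on an open subset without being zero. One has to show that these pieces fit together with coherent cohomology to form an analytic group. We do so in this article.

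\subsection{Main results and plan of the article}
The groups that appear are coverings of groups of the following kind.

\begin{definition}
A \emph{Raynaud group} is a commutative rigid group over $C$ which is an extension of the generic fibre of a formal abelian scheme over $\O_C$ by $\Gm^r\times\Ga^s$. The integer $r$ is its \emph{toric rank}.
\end{definition}

\begin{theorem}\label{main}
Let $n\geq 0$ and $\tau\in\{\et,v\}$. There is an exact sequence of $v$-sheaves
\[ 0\to\underline{\Lambda}\to G\to\P^n_\tau\to\underline{N}\to 0, \]
where $\Lambda$ and $N$ are countable discrete groups of finite rank, and $G$ is a connected smooth commutative rigid group of dimension $\dim_CH^n_\tau(X,\O)$. Moreover, $G$ is an extension of a Raynaud group of toric rank $\dim_\Q H^n_\et(X,\Q)$ by a discrete torsion group.
\end{theorem}

Here $H^n_\et(X,\Q)$ is the rational cohomology of the topological space underlying the Berkovich space of $X$. We assume neither that $X$ is algebraic nor that it has a semistable model.

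\begin{corollary}\label{cor}
\emph{(i)} The sheaf $\P^n_\tau$ is a diamond, and there is an exact sequence
\[ 0\to\Lambda\to G(C)\to H^n_\tau(X,\Gm)\to N\to 0. \]

\emph{(ii)} Let $S$ be a connected smooth rigid space over $C$, let $x\in H^n_\et(X\times S,\Gm)$, and let $Z$ be the set of $s\in S(C)$ with $x_s=0$. Then $Z$ is the image of the $C$-points of a Zariski closed subspace of an \'etale covering space of $S$, and this subspace is locally defined by $\dim H^n(X,\O)$ equations. If $Z$ contains the $C$-points of a non-empty open subspace, then $Z=S(C)$.
\end{corollary}

\begin{remark}
The subgroup $\Lambda\subset G(C)$ need not be closed. For a product of two Tate curves with parameters $q,q'$, the identity component of $\P^2_\et$ is a quotient of $\Gm$ by a group containing $q$ and $q'$ (Example \ref{tate}).
\end{remark}

Section \ref{secsheaves} collects what we need about $v$-sheaves. To a product $E$ of a torus and an abeloid variety with good reduction, it attaches an exact sequence
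\[ 0\to\U(E)\to\widetilde{E}_\Q\to\overline{E}\to 0. \]
Here $\widetilde E$ is the $p$-adic universal cover of $E$, the sheaf $\U(E)$ is a Banach--Colmez space, and $\overline E$ is one of the non-analytic sheaves mentioned above. In Section \ref{secraynaud} we prove a criterion for an extension of $\overline E$ by a vector group to be analytic.

\begin{theorem}\label{unif}
Let $V$ be a finite-dimensional $C$-vector space, and let $\beta:\U(E)\to V\otimes\Ga$ be a morphism whose kernel on $C$-points is finite-dimensional over $\Q_p$. Then the pushout $Q(\beta)$ of $\widetilde E_\Q$ along $\beta$ is isomorphic to $G_0\otimes\Q$, for a Raynaud group $G_0$ of dimension $\dim V$ with the same toric rank as $E$.
\end{theorem}

By a theorem of Le Bras \cite{LB}, $\beta$ comes from a morphism of coherent sheaves on the Fargues--Fontaine curve. We enlarge its kernel to a trivial bundle. By the classification of Scholze and Weinstein \cite{SW1}, this amounts to replacing the abeloid part of $E$ by another lift of its reduction, adapted to $\beta$.

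In Section \ref{secmotives} we show that, rationally and up to constant sheaves, $R^n\pi_*(\Gm/\Gh)$ is of the form $\overline E$. Since no good model of $X$ is available, we use Ayoub's rigid analytic motives. Section \ref{secfinal} identifies $\P^n_\tau$, up to constant sheaves, with some $Q(\beta)$, and verifies the hypothesis of Theorem \ref{unif}. This verification rests on Frobenius weights and on the de Rham comparison theorem. It uses a compatibility of Chern classes proved in the appendix.

\begin{remark}
Several ingredients go back to earlier work. The d\'evissage of $\Gm$ through $\Gh$ is taken from Heuer \cite{HeuLine,HeuPic}, who also studied the dependence of $\widetilde E$ on the lift \cite{HeuUnif}. The construction of $E$ is a rigid analogue of the derived Albanese functor of Barbieri-Viale and Kahn \cite{BK}. Its toric part, and the relation of that part with weight zero, are due to Berkovich \cite{Berk} and Vezzani \cite{VezBerk}. Proposition \ref{inj} is in the spirit of the theorem of Berthelot, Esnault and R\"ulling \cite{BER}, which controls the Witt vector cohomology of a special fibre by the coherent cohomology of the generic fibre.
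\end{remark}

\begin{notation}
We write $k=\overline{\mathbf F}_p$ for the residue field of $C$, and $\mathcal F_\Q=\mathcal F\otimes\Q$ for an abelian sheaf $\mathcal F$. We use two sites: the site $\mathrm{Sm}_C$ of smooth rigid spaces with the \'etale topology, and the site $\mathrm{Perf}_C$ of perfectoid spaces (of bounded cardinality) with the $v$-topology. Smooth rigid spaces embed fully faithfully into $v$-sheaves \cite[Prop.~10.2.3]{SW2}. A $v$-torsor under a discrete group over a smooth rigid space is representable by an \'etale morphism \cite[Lem.~10.13, 15.6]{Diamonds}.
\end{notation}

\section{Some abelian sheaves}\label{secsheaves}

This section introduces the sheaves used in the rest of the text and states the results about them that we take from the literature.

\subsection{Negligible sheaves}

\begin{definition}
An abelian sheaf on $\mathrm{Sm}_C$ or $\mathrm{Perf}_C$ is \emph{negligible} if it is the constant sheaf attached to a countable discrete group of finite rank. A \emph{weak isogeny} is a morphism with negligible kernel and cokernel.
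\end{definition}

\begin{lemma}
Negligible sheaves form a Serre subcategory.
\end{lemma}
\begin{proof}
In both sites, every non-empty object covers $\Spa(C)$. Hence $\underline{\mathcal F(C)}\to\mathcal F$ is injective for every sheaf $\mathcal F$. So a morphism from a constant sheaf has constant image and constant kernel. This gives stability under quotients and subobjects. Stability under extensions follows from $H^1(\Spa(C),\underline\Lambda)=0$.
\end{proof}

\subsection{Reductions and universal covers}\label{red}
Let $B$ be the generic fibre of a formal abelian scheme $\mathcal B$ over $\O_C$, and let $E=\Gm^r\times B$. The topologically $p$-torsion elements form an open subgroup $\widehat E\subset E$. It is the generic fibre of the $p$-divisible group $\mu_{p^\infty}^r\times\mathcal B[p^\infty]$, and the logarithm $\widehat E\to\Lie(E)\otimes\Ga$ is \'etale and surjective with kernel $E[p^\infty]$ (see \cite{Fargues}). Put
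\[ \overline E=(E/\widehat E)_\Q,\qquad \widetilde E=\varprojlim_{\times p}E,\qquad \U(E)=\varprojlim_{\times p}\widehat E. \]
On both sites we have an exact sequence
\begin{equation}\label{seqlog}
0\to\Lie(E)\otimes\Ga\to E_\Q\to\overline E\to 0.
\end{equation}
Multiplication by $p$ is surjective on $\widehat E$ and bijective on $E/\widehat E$. So on $\mathrm{Perf}_C$ we also have an exact sequence
\begin{equation}\label{sequniv}
0\to\U(E)\to\widetilde E_\Q\to\overline E\to 0,
\end{equation}
which maps to \eqref{seqlog}. We write $\U=\U(\Gm)$. The map $\theta:\U\to\Ga$ is surjective with kernel $\Q_p(1)$.

Since $\widehat E$ is open in $E$ and both are partially proper, the \'etale stalk of $\overline E$ at a point of a rigid space is $(E(L)/\widehat E(L))_\Q$, where $L$ is the completed algebraic closure of the residue field. In particular $\overline E$ is overconvergent.

\subsection{Direct images}
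The next proposition gathers results of Scholze \cite{Hodge} and Heuer. See \cite[Th.~2.12 and its proof]{HeuPic}, and \cite[\S 2, Prop.~4.1]{HeuTors} for (iii).

\begin{proposition}\label{basechange}
Let $S$ be affinoid perfectoid over $C$.
\begin{enumerate}
\item[(i)] We have $R\Gamma_\tau(X\times S,\O)=R\Gamma_\tau(X,\O)\otimes_C\O(S)$, and $R\Gamma_v(X,\O)=R\Gamma_\et(X,\Q_p)\otimes C$.
\item[(ii)] The sheaf $R^j\pi_{\tau*}\Z/m$ is constant, with value the finite group $H^j_\et(X,\Z/m)$.
\item[(iii)] Constant sheaves and the sheaves $\overline E$ are $v$-sheaves. Their \'etale cohomology and their $v$-cohomology agree on $S$ and on $X\times S$.
\item[(iv)] The exact functor $\mathcal F\mapsto\mathcal F^\diamond$, from sheaves on $\mathrm{Sm}_C$ to sheaves on $\mathrm{Perf}_C$, which extends the diamond functor, sends $R^j\pi_*\Gb$ to $R^j\pi_*\Gb$.
\end{enumerate}
\end{proposition}

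Let $\mu$ be the sheaf of all roots of unity. By (i) and (iii), the functor $S\mapsto R\Gamma_\tau(X\times S,\mathcal F)$ satisfies $v$-descent for $\mathcal F=\mu,\Ga,\Gb$, hence also for $\GmQ$ and $\Gm$. We denote by $R\pi_{\tau*}\mathcal F$ the resulting complex of $v$-sheaves. For $\mu$ and $\Gb$ it does not depend on $\tau$. From (i) and (ii) we also get
\begin{equation}\label{RpiU}
R\pi_{v*}\U=R\Gamma_\et(X,\Q_p)\otimes_{\Q_p}\U.
\end{equation}

\subsection{Recollections on the Fargues--Fontaine curve}
Let $i$ be the inclusion of the point $\infty$, with residue field $C$, into the Fargues--Fontaine curve of $C^\flat$. We use the following consequences of the classification of vector bundles \cite{FF}. A bundle has slopes $\leq 0$ if and only if its $H^0$ is finite-dimensional over $\Q_p$. It has slopes $\geq 0$ if and only if its $H^1$ vanishes. It is trivial if all its slopes are $0$.

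For a coherent sheaf $\mathcal F$, let $\BC(\mathcal F)$ be the $v$-sheaf of its sections on the relative curves. Thus $\BC(\O)=\underline{\Q_p}$, $\BC(\O(1))=\U$ and $\BC(i_*V)=V\otimes\Ga$.

\begin{theorem}[{Le Bras \cite[Th.~7.1 and its proof]{LB}}]\label{lebras}
The functor $\BC$, from coherent sheaves with non-negative slopes (torsion sheaves included) to abelian $v$-sheaves, is exact and fully faithful.
\end{theorem}

\begin{theorem}[{Scholze--Weinstein \cite[\S\S 5.1--5.2]{SW1}, \cite[Th.~14.1.1]{SW2}}]\label{sw}
A $p$-divisible group $\Gamma$ over $\O_C$ has a vector bundle $\E(\Gamma)$, with slopes in $[0,1]$, sitting in an exact sequence
\[ 0\to T_p\Gamma\otimes\O\to\E(\Gamma)\to i_*\Lie(\Gamma)\to 0. \]
The sheaf $\BC(\E(\Gamma))$ is the universal cover of $\Gamma$, and the second map induces the logarithm. Every exact sequence $0\to T\otimes\O\to\E\to i_*L\to 0$, with $T$ finite free over $\Z_p$, $\E$ a vector bundle and $L$ a $C$-vector space, arises in this way. Every isomorphism $\E(\Gamma)\simeq\E(\Gamma')$ is induced by a quasi-isogeny over $\O_C/p$.
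\end{theorem}

We write $\E(B)=\E(\mathcal B[p^\infty])$ and $\E(E)=\O(1)^r\oplus\E(B)$, so that $\U(E)=\BC(\E(E))$.

\section{Raynaud groups and modifications of vector bundles}\label{secraynaud}

The aim of this section is to prove Theorem \ref{unif}. If $\E$ is a vector bundle on the curve and $F$ is a subspace of its fibre $\E_\infty$, we write $\E_F$ for the kernel of $\E\to i_*(\E_\infty/F)$.

\subsection{Changing the lift}

\begin{lemma}\label{enlarge}
Suppose that $\E$ has slopes $\geq 0$ and that $\E_F$ has slopes $\leq 0$. Then there is a subspace $\omega\supset F$ such that $\E_\omega$ is trivial.
\end{lemma}
\begin{proof}
Choose $\omega\supset F$ maximal such that $\E_\omega$ has slopes $\leq 0$. Suppose that $\E_\omega$ is not trivial, so that $H^1(\E_\omega)\neq 0$. As $H^1(\E)=0$, the boundary map $\E_\infty/\omega\to H^1(\E_\omega)$ is surjective. It is therefore non-zero on some line $\omega'/\omega$.

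By maximality, $\E_{\omega'}$ has a subbundle $\mathcal P$ of positive degree. The bundle $\mathcal P\cap\E_\omega$ has slopes $\leq 0$ and degree at least $\deg\mathcal P-1\geq 0$. So it is trivial, and $\mathcal P$ surjects onto $i_*(\omega'/\omega)$. Since $H^1(\O)=0$, the map $H^0(\mathcal P)\to\omega'/\omega$ is surjective. Hence the boundary map vanishes on $\omega'/\omega$, a contradiction.
\end{proof}

\begin{lemma}\label{relift}
Let $\omega_B\subset\E(B)_\infty$ be such that $\E(B)_{\omega_B}$ is trivial. There are a formal abelian scheme over $\O_C$, with generic fibre $B'$, and an isomorphism $\widetilde B\simeq\widetilde{B'}$, which identifies $\U(B)$ with $\U(B')$ and $H^0(\E(B)_{\omega_B})$ with $V_pB'$.
\end{lemma}
\begin{proof}
By Theorem \ref{sw}, the modification $\E(B)_{\omega_B}\subset\E(B)$ is that of a $p$-divisible group $\Gamma'$. The identification $\E(B)=\E(\Gamma')$ comes from a quasi-isogeny $\rho$ from $\mathcal B[p^\infty]$ to $\Gamma'$ over $\O_C/p$. Choose $m$ such that $p^m\rho$ is an isogeny. The quotient of $\mathcal B_{\O_C/p}$ by its kernel is an abelian scheme with $p$-divisible group $\Gamma'_{\O_C/p}$. By the Serre--Tate theorem, it lifts to a formal abelian scheme $\mathcal B'$ with $p$-divisible group $\Gamma'$.

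The sheaf $\widetilde B$ is attached to the presheaf $\Spa(R,R^+)\mapsto\varprojlim_{\times p}\mathcal B(R^+)$. This limit equals $\varprojlim_{\times p}\mathcal B(R^+/p)$, because each map $\mathcal B(R^+/p^j)\to\mathcal B(R^+/p)$ is surjective with kernel killed by a power of $p$. The same holds for $\mathcal B'$. Our isogeny has $p$-power degree, so it induces an isomorphism $\widetilde B\simeq\widetilde{B'}$. Dividing it by $p^m$ gives the result.
\end{proof}

\subsection{Construction of the Raynaud group}

\begin{proof}[Proof of Theorem \ref{unif}]
Write $E=\Gm^r\times B$ and $\E=\E(E)$. By definition,
\[ Q(\beta)=(\widetilde E_\Q\oplus V\otimes\Ga)/\{(x,-\beta x):x\in\U(E)\}. \]
By Theorem \ref{lebras}, $\beta$ comes from a morphism $\E\to i_*V$, that is, from a linear map $b:\E_\infty\to V$. Let $F$ be its kernel. By hypothesis $H^0(\E_F)$ is finite-dimensional. So Lemma \ref{enlarge} gives $\omega\supset F$ with $\E_\omega$ trivial. Put $\mathbb V=H^0(\E_\omega)$ and $L=\E_\infty/\omega$. Then $\dim L=\deg\E=r+\dim B$.

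Since $F\subset\omega$, the projection $\E_\infty\to L$ factors through $b$. We may therefore write $V=L\oplus W$ and $\beta=(\lambda,\beta_W)$, where $\lambda:\U(E)\to L\otimes\Ga$ is surjective with kernel $\underline{\mathbb V}$. It follows that
\begin{equation}\label{Qbeta}
Q(\beta)=(\widetilde E_\Q\oplus W\otimes\Ga)/\{(x,-\beta_Wx):x\in\underline{\mathbb V}\}.
\end{equation}

Let $\omega_B$ be the image of $\omega$ in $\E(B)_\infty$, and let $\omega_0$ be the intersection of $\omega$ with the fibre of $\O(1)^r$. We have an exact sequence
\[ 0\to(\O(1)^r)_{\omega_0}\to\E_\omega\to\E(B)_{\omega_B}\to 0. \]
The first term has degree $\dim\omega_0$ and lies in a trivial bundle, so $\omega_0=0$ and this term is $\Q_p(1)^r\otimes\O$. The last term is a quotient of degree $0$ of a trivial bundle, hence trivial. Lemma \ref{relift} gives $B'$, an identification $\widetilde E=\widetilde{\mathbf G}_m^r\times\widetilde{B'}$, and an exact sequence
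\[ 0\to\Q_p(1)^r\to\mathbb V\to V_pB'\to 0. \]
Choose a lattice $T\subset\mathbb V$ which is an extension of $T_pB'$ by $\Z_p(1)^r$, and set
\[ G_0=(\widetilde E\oplus W\otimes\Ga)/\{(x,-\beta_Wx):x\in\underline T\}. \]
By \eqref{Qbeta}, $G_0\otimes\Q=Q(\beta)$. The elements of $\Z_p(1)^r$ are sections of $\E$ vanishing at $\infty$, so $\beta$ kills them. This gives an exact sequence of $v$-sheaves
\[ 0\to\Gm^r\times(W\otimes\Ga)\to G_0\to B'\to 0. \]

It remains to show that this $v$-torsor over $B'$ is an analytic torsor. We first find a section near the origin. The morphism $\U(E)\to G_0$, $x\mapsto(x,-\beta_Wx)$, factors through $H=\U(E)/\underline T$, and we have a commutative square
\[ \xymatrix{ H\ar[r]\ar[d]_\lambda & \widehat{B'}\ar[d]^{\log}\\ L\otimes\Ga\ar[r] & \Lie(B')\otimes\Ga. } \]
The vertical maps are torsors under the discrete groups $\mathbb V/T$ and $B'[p^\infty]$, so they are local isomorphisms at the origin. The bottom map is the linear surjection $\E_\infty/\omega\to\E(B)_\infty/\omega_B$. Hence the top map has a section near the origin, and so does $G_0\to B'$.

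Let $\nu$ be the morphism from the $v$-site of $B'$ to its \'etale site. Both $R^1\nu_*\Ga$ and $R^1\nu_*\Gm$ are isomorphic to $\Omega^1_{B'}$ (\cite{Hodge}, \cite{HeuLine}). The obstruction for $G_0$ to be an \'etale torsor is thus a section of a vector bundle on the connected smooth space $B'$. It vanishes near the origin, hence everywhere. \'Etale torsors under $\Gm^r\times\Ga^s$ are locally trivial for the analytic topology. So $G_0$ is a Raynaud group, of toric rank $r$ and dimension $r+\dim B+\dim W=\dim V$.
\end{proof}

\begin{remark}
The group $G_0$ depends on the choice of $\omega$. If $b$ is injective, every $\omega$ with $\E_\omega$ trivial is allowed. Similarly, in complex geometry, the universal vector extension of an abelian variety of dimension $g$ is analytically $(\mathbf C^\times)^{2g}$, whatever its Hodge filtration.
\end{remark}

\section{The cohomology of $\Gb$}\label{secmotives}

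In this section we work on $\mathrm{Sm}_C$. The maps $\log$ and $d\log$ define a morphism from the complex $[\Gh\to\Gm]$ to the shifted de Rham complex $\Omega^\bullet[1]$. For $Y$ smooth and proper, this gives a Chern class
\[ c_1^\dR:H^n(Y,\Gb)\to H^{n+1}_\dR(Y). \]
We shall prove the following result.

\begin{theorem}\label{motivic}
Let $a_1,\dots,a_r$ be a basis of $H^n_\et(X,\Q)$. There are an abelian variety $B$ with good reduction, defined over a finite extension of $K$, and a morphism
\[ \gamma:\overline E[-n]\to R\pi_*\Gb,\qquad E=\Gm^r\times B, \]
given on $\Gb^r$ by cup product with the $a_j$, with the following properties.
\begin{enumerate}
\item[(i)] The induced morphism $\overline E\to R^n\pi_*\Gb$ is a weak isogeny.
\item[(ii)] Let $c\in H^n(X\times B,\Gb)$ be the class of the composite $\Q[B]\to\overline B\to R\pi_*\Gb[n]$. The map
\[ C^r\oplus H^1_\dR(B)^*\to H^n_\dR(X) \]
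defined by the $a_j$ and by the K\"unneth component of type $(n,1)$ of $c_1^\dR(c)$ is injective.
\end{enumerate}
\end{theorem}

\subsection{Recollections on rigid analytic motives}
All motives have rational coefficients. Let $\mathbf B^1$ be the closed unit disc. The category $\mathrm{RigDA}^{\rm eff}(C)$ is the full subcategory of $\mathbf B^1$-invariant objects in the derived category of sheaves of $\Q$-vector spaces on $\mathrm{Sm}_C$. The motive $M(Y)$ is the $\mathbf B^1$-localization of $\Q[Y]$. Let $\mathrm{DA}(k)$ be the category of motives over $k$. We use four facts.

\begin{enumerate}
\item[(a)] The category $\mathrm{RigDA}^{\rm eff}(C)$ embeds fully faithfully into the category $\mathrm{RigDA}(C)$ obtained by inverting $\Q(1)$ (the cancellation theorem of \cite[\S 2.5]{Ayoub}, together with \cite{VezTr}).

\item[(b)] There is a tensor functor $\xi:\mathrm{DA}(k)\to\mathrm{RigDA}(C)$ with $\xi M(\mathcal Y_k)=M(\mathcal Y_C)$ for every smooth formal scheme $\mathcal Y$ over $\O_C$. Let $\D$ be the thick subcategory generated by the $\xi M(Z)$, with $Z$ smooth and projective over $k$. Then $\D$ consists of effective motives and contains $M(Y)$ for every quasi-compact separated smooth $Y$. Indeed, motives of spaces with good reduction are compact generators \cite[Th.~2.5.34]{Ayoub}, and one applies de Jong's theorem over $k$.

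\item[(c)] For $M,M'$ compact in $\mathrm{DA}(k)$, we have (\cite{AGV}, \cite[Th.~1.3]{BGV})
\[ \Hom(\xi M,\xi M')=\Hom(M,M')\oplus\Hom(M,M'(-1)[-1]). \]

\item[(d)] Motives of dagger spaces and of rigid spaces form equivalent categories, so that overconvergent de Rham cohomology defines a realization $H^*_\dR$ on $\D$ \cite{VezMW}. There is an exact tensor functor $\Psi$ from $\D$ to compact objects of $\mathrm{DA}(k)$ such that $\Psi\xi=\mathrm{id}$ and $H^*_\dR(M)\simeq H^*_{\rm rig}(\Psi M)\otimes C$, functorially in $M$ \cite[Th.~1.3, 1.7]{BGV}.
\end{enumerate}

For an abelian variety $A$, the sheaf $A_\Q$ defines a motive $M_1(A)$. It is the direct summand of $M(A)$ on which multiplication by $m$ acts as $m$ (see \cite{AEH}). The Poincar\'e bundle gives a perfect pairing $M_1(A)\otimes M_1(A^\vee)\to\Q(1)[2]$.

We also use the Breen--Deligne resolution \cite[Th.~4.5]{Condensed}: an abelian sheaf $\mathcal F$ has a functorial resolution whose terms are finite sums of sheaves $\Z[\mathcal F^j]$.

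The first assertion of the next lemma is known; it is the definition of the Tate twist in \cite{BerkMot}.

\begin{lemma}\label{bar}
We have $\Gb=\Q(1)[1]$. If $B$ is an abelian variety with good reduction, then $\overline B=\xi M_1(B_k)$.
\end{lemma}
\begin{proof}
Let $E$ be $\Gm$ or $B$. We first check that $\overline E$ is $\mathbf B^1$-invariant. By the description of its stalks in \S\ref{red} and by \cite[\S\S 8.2--8.3]{Huber}, it suffices to show that $R\Gamma(\mathbf B^1_L,\overline E)=\overline E(L)$ for $L$ complete and algebraically closed. Since the coefficients are rational, this cohomology can be computed on the Berkovich disc, which is contractible of dimension $1$. (In the same way, the constant sheaf $\Q$ is $\mathbf B^1$-invariant.)

Let $\ell$ be the residue field of $L$. At a point of the disc, the residue field of the valuation is $\ell$ or $\ell(t)$. As $B_k(\ell(t))=B_k(\ell)$, the sheaf $\overline B$ is constant on the Berkovich disc, and the claim follows. For $\Gb$, use \eqref{seqlog}: the disc has no higher coherent cohomology, its Picard group is trivial, and each unit on it is a constant times a section of $\Gh$.

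The sheaf $\Ga$ is contracted by the homotopy $\Ga\otimes\Q[\mathbf B^1]\to\Ga$ given by multiplication. By \eqref{seqlog}, $\overline E$ is therefore the $\mathbf B^1$-localization of $E_\Q$. By the Breen--Deligne resolution, $E_\Q$ is the derived analytification of the corresponding algebraic sheaf. For $\Gm$, that sheaf is $\Q(1)[1]$. For $B$, we find that $\overline B$ is the summand of $M(B)=\xi M(B_k)$ on which multiplication by $m$ acts as $m$.
\end{proof}

\subsection{Truncation in weights $0$ and $1$}
Let $Z$ be a connected smooth projective variety over $k$, with a base point. Let $M_{\geq2}(Z)$ be the fibre of the morphism $M(Z)\to\Q\oplus M_1(\Alb\,Z)$. Let $\D_{\geq2}\subset\D$ be the thick subcategory generated by the $\xi M_{\geq2}(Z)$. Let $\D_{\leq1}\subset\D$ be the one generated by $\Q$ and the $\xi M_1(A)$, for $A$ an abelian variety over $k$.

\begin{lemma}\label{trunc}
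Every object of $\D_{\leq1}$ is a finite sum of shifts of $\Q$ and of objects $\xi M_1(A)$. We have $\Hom(\D_{\geq2},\D_{\leq1})=0$, and every $M\in\D$ lies in an exact triangle
\[ M_{\geq2}\to M\to M_{\leq1} \]
with $M_{\geq2}\in\D_{\geq2}$ and $M_{\leq1}\in\D_{\leq1}$.
\end{lemma}
\begin{proof}
The sheaves $\Q$ and $A_\Q$ are constant for the Zariski topology on $Z$, and $A(k)$ is torsion. So the graded groups
\[ \Hom^*(M(Z),\Q)=\Q,\qquad \Hom^*(M(Z),M_1(A))=\Hom(\Alb\,Z,A)_\Q \]
are concentrated in degree $0$. They do not change if $Z$ is replaced by $Z\times\P^1$. Hence the second summand in (c) vanishes when the source is effective and the target is a shift of $\Q$ or of $M_1(A)$.

It follows that there are no non-zero morphisms from $\xi M_{\geq2}(Z)$ to shifts of $\Q$ or of $\xi M_1(A)$. It also follows that the finite sums of these last objects have no morphisms of non-zero degree between them, and form a semisimple abelian category, by Poincar\'e reducibility. This proves the first two assertions. By orthogonality, the objects admitting a triangle as stated form a thick subcategory. It contains the generators of $\D$.
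\end{proof}

\begin{lemma}\label{const}
If $M\in\D_{\geq2}$, the cohomology sheaves of $\iHom(M,\Gb)$ are negligible.
\end{lemma}
\begin{proof}
We claim that $\Hom^*(M,\Q(1))$ is finite-dimensional and that, for $M'\in\D$, the product map
\[ \Hom^*(M,\Q(1))\otimes\Hom^*(M',\Q)\to\Hom^*(M\otimes M',\Q(1)) \]
is bijective. Both sides are cohomological in each variable, so we may take $M=\xi M_{\geq2}(Z)$ and $M'=\xi M(Z')$, with $Z'$ connected, smooth and projective.

We apply (c). Its second summand is made of morphisms from $M_{\geq2}(Z)\otimes M(Z')$ to shifts of $\Q$, and vanishes because $Z\times Z'$ is connected. Since $k^\times$ and the groups of $k$-points of abelian varieties are torsion, $\Hom^*(M(Z\times Z'),\Q(1))$ is concentrated in degree $2$, where it equals
\[ \NS(Z\times Z')_\Q=\NS(Z')_\Q\oplus\Hom(\Alb\,Z',(\Alb\,Z)^\vee)_\Q\oplus\NS(Z)_\Q. \]
The first two summands are the contributions of $\Q$ and of $M_1(\Alb\,Z)$. So both sides of the product map are $\NS(Z)_\Q$, which proves the claim.

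Now take $M'=M(S)$ with $S$ smooth affinoid, so that $\Hom^*(M',\Q)=H^*_\et(S,\Q)$, and sheafify in $S$.
\end{proof}

\begin{lemma}\label{weights}
For $M\in\D$, the map $H^*_\dR(M_{\leq1})\to H^*_\dR(M)$ is injective.
\end{lemma}
\begin{proof}
We must show that $M_{\leq1}\to M_{\geq2}[1]$ has zero realization. By (d), we may apply $\Psi$ and use rigid cohomology. The motive $\Psi M_{\geq2}$ is built from finitely many $M_{\geq2}(Z)$ by shifts, cones and retracts. This construction descends to a finite field, as do $\Psi M_{\leq1}$ and the morphism.

The rigid cohomology of $M_{\geq2}(Z)$ is $\bigoplus_{j\geq2}H^j_{\rm rig}(Z)$. By \cite{KM}, Frobenius therefore has weights $\geq2$ on the cohomology of $\Psi M_{\geq2}$, and weights $0$ and $1$ on that of $\Psi M_{\leq1}$. So the induced map is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{motivic}]
By Lemma \ref{trunc}, we can write
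\[ M(X)_{\leq1}=\bigoplus_j\big(\Q^{r_j}[j]\oplus\xi M_1(A_j)[j-1]\big). \]
The components of $M(X)\to\Q^{r_j}[j]$ form a basis of $H^j_\et(X,\Q)$. For $j=n$ we may take the given basis.

Each $A_j^\vee$ is isogenous to a principally polarized abelian variety, defined over a finite field. This one lifts to an abelian variety $B_j$ with good reduction over a finite extension of $K$. Put $E_j=\Gm^{r_j}\times B_j$. By (a), Lemma \ref{bar} and the Poincar\'e pairing,
\[ \iHom(M(X)_{\leq1},\Gb)=\bigoplus_j\overline{E}_j[-j]. \]
We obtain an exact triangle
\[ \bigoplus_j\overline E_j[-j]\to R\pi_*\Gb\to\iHom(M(X)_{\geq2},\Gb). \]
Let $B=B_n$, and let $\gamma$ be the restriction of the first arrow to the $n$-th summand. Assertion (i) follows from Lemma \ref{const}.

For (ii), we express $c_1^\dR$ through the realization. A dagger space and its completion have the same small \'etale topos \cite[Appendix]{VezMW}, and by density the sheaves $\Gb$ defined on the two agree. So $\log$ and $d\log$, applied to overconvergent functions, define a class $\eta$ in the one-dimensional space $H^1_\dR(\Gb)$. It is non-zero, since its pullback to $\Gm$ is $dT/T$. For $Y$ smooth and proper and $y:M(Y)\to\Gb[n]$, we have $c_1^\dR(y)=y^*\eta$.

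By construction, $c$ is the composite
\[ M(X)\otimes M(B)\to\xi M_1(A_n)[n-1]\otimes\xi M_1(B_k)\to\Gb[n], \]
and the last arrow is a perfect pairing. This pairing identifies $H^1_\dR(B)^*$ with the realization of $\xi M_1(A_n)$. The map of (ii) then becomes $H^n_\dR(M(X)_{\leq1})\to H^n_\dR(X)$, which is injective by Lemma \ref{weights}.
\end{proof}

\section{The higher Picard functors as quotients of rigid groups}\label{secfinal}

We return to $\mathrm{Perf}_C$. Fix $n$, and let $E=\Gm^r\times B$, $\gamma$ and $c$ be as in Theorem \ref{motivic}. By Proposition \ref{basechange}(iv), $\gamma$ defines a morphism of complexes of $v$-sheaves, and $\overline E\to R^n\pi_*\Gb$ is still a weak isogeny.

\subsection{A morphism of Banach--Colmez spaces}

\begin{lemma}\label{vanish}
We have $R\Hom(\widetilde B,\Ga)=R\Hom(\widetilde B,\U)=0$.
\end{lemma}
\begin{proof}
Multiplication by $p$ is bijective on $\widetilde B$, while $\O^+$ and $\underline{\Z_p}$ are derived $p$-complete. So $R\Hom(\widetilde B,-)$ vanishes on these two sheaves. The powers of $\widetilde B$ are quasi-compact and quasi-separated. By the Breen--Deligne resolution, the functors $\mathrm{Ext}^j(\widetilde B,-)$ therefore commute with filtered colimits. Hence they vanish on $\Ga$ and on $\underline{\Q_p}$, and so on $\U$.
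\end{proof}

The sequences \eqref{sequniv} and \eqref{seqlog} give boundary morphisms
\[ \delta:\overline E\to\U(E)[1],\qquad \partial:R\pi_*\Gb\to R\pi_{v*}\U[1],\qquad \partial_\tau:R\pi_*\Gb\to R\pi_{\tau*}\Ga[1]. \]
Let $\iota:R\pi_{\et*}\Ga\to R\pi_{v*}\Ga$ be the natural map. Omitting shifts, we have $\partial_v=\theta\partial=\iota\partial_\et$.

\begin{lemma}\label{alphabeta}
There are morphisms
\[ \alpha:\U(E)[-n]\to R\pi_{v*}\U,\qquad \beta_\tau:\U(E)[-n]\to R\pi_{\tau*}\Ga \]
such that $\alpha\delta=\partial\gamma$, $\beta_\tau\delta=\partial_\tau\gamma$ and $\beta_v=\theta\alpha=\iota\beta_\et$.
\end{lemma}
\begin{proof}
On $\U^r$, let $\alpha$ be the cup product with the $a_j$, and let $\beta_\tau$ be $\theta$ followed by this cup product. The relations hold because cup product is natural in the coefficients.

The two targets are finite sums of shifts of $\U$ and of $\Ga$. By Lemma \ref{vanish}, there are therefore unique morphisms $\alpha$ and $\beta_\tau$ on $\U(B)[-n]$ satisfying the first two relations. The last relations follow from uniqueness.
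\end{proof}

Put $H=H^n_\et(X,\Q_p)$. By \eqref{RpiU}, $\alpha$ induces a morphism $\alpha^n:\U(E)\to H\otimes\U$.

\begin{proposition}\label{inj}
The morphism $\alpha^n$ is injective on $C$-points.
\end{proposition}
\begin{proof}
By Theorem \ref{lebras}, $\alpha^n$ comes from a morphism of vector bundles $\E(E)\to H\otimes\O(1)$. It suffices to show that this morphism is injective at the generic point. This can be tested over $B_\dR$, the fraction field of the completed local ring at $\infty$. The bundles $T_pE\otimes\O$ and $\E(E)$ agree generically. So we must show that the $B_\dR$-linear map
\begin{equation}\label{period}
T_pE\otimes B_\dR\to H\otimes B_\dR
\end{equation}
which extends $\alpha^n:T_pE\to H\otimes\U(C)\subset H\otimes B_\dR$ is injective.

On the $j$-th copy of $\Z_p(1)$, this map is $t\mapsto a_j\otimes t$. To describe it on $T_pB$, note that the pullback of \eqref{sequniv} along $B\to\overline B$ is the pushout of
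\[ 0\to\underline{T_pB}\to\widetilde B\to B\to 0 \]
along $\underline{T_pB}\to\U(B)$. The torsor $\widetilde B\to B$ corresponds to the canonical element of $H^1_\et(B,\Z_p)\otimes T_pB$. By the relation $\alpha\delta=\partial\gamma$, the image of this element under $\alpha$ is, up to sign,
\[ \partial c\in H^{n+1}_v(X\times B,\U)=H^{n+1}_\et(X\times B,\Q_p)\otimes\U(C). \]
Thus the restriction of $\alpha^n$ to $T_pB$ is, up to sign, the K\"unneth component of type $(n,1)$ of $\partial c$.

The de Rham comparison isomorphism respects K\"unneth decompositions and the classes $a_j$. By Proposition \ref{chern}, it sends $\partial c$ to $\pm c_1^\dR(c)$. Hence \eqref{period} has the same rank as the map of Theorem \ref{motivic}(ii). This rank is $r+2\dim B$, which is the rank of $T_pE$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Put $V=H^n_\tau(X,\O)$ and $\P_\Q=R^n\pi_{\tau*}\GmQ$. Let $\beta:\U(E)\to V\otimes\Ga$ be the morphism induced by $\beta_\tau$. By Lemma \ref{alphabeta} and Proposition \ref{basechange}(i), the kernel of $\beta$ is contained in that of
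\[ \U(E)\xrightarrow{\ \alpha^n\ }H\otimes\U\xrightarrow{\ 1\otimes\theta\ }H\otimes\Ga. \]
By Proposition \ref{inj}, its $C$-points embed into $H\otimes\Q_p(1)$. Theorem \ref{unif} thus gives a Raynaud group $G_0$, of dimension $\dim V$ and toric rank $r$, with $G_0\otimes\Q=Q(\beta)$.

Since $\beta_\tau\delta=\partial_\tau\gamma$, the pair $(\beta_\tau,\gamma)$ extends to a morphism of exact triangles, with middle arrow $\widetilde E_\Q[-n]\to R\pi_{\tau*}\GmQ$. Taking cohomology sheaves and pushing out, we obtain a commutative diagram with exact rows
\[ \xymatrix{
0\ar[r] & V\otimes\Ga\ar[r]\ar@{=}[d] & Q(\beta)\ar[r]\ar[d] & \overline E\ar[r]\ar[d] & 0\\
R^{n-1}\pi_*\Gb\ar[r] & V\otimes\Ga\ar[r] & \P_\Q\ar[r] & R^n\pi_*\Gb. } \]
A torus or an abelian variety has no non-zero homomorphism to $\Ga$. By Theorem \ref{motivic}(i) in degree $n-1$, the first arrow of the bottom row therefore has negligible image. The right vertical arrow is a weak isogeny. The five lemma, applied modulo negligible sheaves, shows that $Q(\beta)\to\P_\Q$ is a weak isogeny.

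The group $G_0$ is divisible and has finite $m$-torsion for every $m$. So $G_0\to Q(\beta)$ is surjective with negligible kernel, and $G_0\to\P_\Q$ is a weak isogeny.

Finally, consider the exact sequence
\[ R^n\pi_*\mu\to\P^n_\tau\to\P_\Q\to R^{n+1}\pi_*\mu. \]
Its outer terms are constant, countable and torsion, by Proposition \ref{basechange}(ii). As $G_0$ is connected, it maps to zero in the last term. So $G'=G_0\times_{\P_\Q}\P^n_\tau$ is an extension of $G_0$ by a countable discrete torsion group $\Delta$, and $G'\to\P^n_\tau$ is a weak isogeny. In particular, $G'$ is a smooth rigid group, \'etale over $G_0$.

Let $G$ be its identity component. Since $G_0$ is connected, $\Delta$ acts transitively on the components of $G'$. Thus $G\to G_0$ is surjective with torsion kernel, and $G'/G$ is negligible. So $G\to\P^n_\tau$ is a weak isogeny, as required.
\end{proof}

\subsection{Consequences and an example}

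\begin{proof}[Proof of Corollary \ref{cor}]
(i) Constant sheaves, $\Ga$ and $\overline E$ have no higher $v$-cohomology on $\Spa(C)$, by Proposition \ref{basechange}. The same then holds successively for $Q(\beta)$, $G_0$, $G$, $G/\underline\Lambda$ and $\P^n_\tau$. So the sequence of Theorem \ref{main} remains exact on $C$-points. As this vanishing holds for every $n$, and as $R\Gamma_v(\Spa(C),R\pi_{\tau*}\Gm)=R\Gamma_\tau(X,\Gm)$, we get $\P^n_\tau(C)=H^n_\tau(X,\Gm)$.

It follows also that $\P^n_\tau$ is a disjoint union of translates of $G/\underline\Lambda$. This sheaf is the quotient of a diamond by an \'etale equivalence relation, hence a diamond \cite[\S 11]{Diamonds}.

(ii) The class $x$ defines a morphism $S\to\P^n_\et$. By (i), $Z$ is the set of $C$-points of its fibre over $0$. We may assume that $Z$ is non-empty. As $S$ is connected, the morphism then factors through $G/\underline\Lambda$. Pulling back $G$ gives a $\Lambda$-torsor $S'\to S$ and a morphism of rigid spaces $f:S'\to G$. The set $Z$ is the image of $f^{-1}(0)(C)$, and $f^{-1}(0)$ is locally defined by $\dim G$ equations.

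Suppose that $Z$ contains the $C$-points of a non-empty open subspace. Then on the $C$-points of some small ball in $S'$, the map $f$ takes its values in the countable set $\Lambda$. So $f$ is constant on this ball, hence on the connected component of $S'$ containing it. That component surjects onto $S$.
\end{proof}

\begin{example}\label{tate}
Let $X$ be the product of the Tate curves $\Gm/q^\Z$ and $\Gm/q'^\Z$, and take $n=2$, $\tau=\et$. Let $e,e'\in H^1_\et(X,\Z)$ be the classes of the two uniformizations. Here $r=\dim V=1$, so $B=0$ and $e\cup e'$ generates $V$. The diagram in the proof of Theorem \ref{main} shows that cup product with $e\cup e'$ is a weak isogeny $\Gm\to\P^2_\et$.

On $\Gm/q^\Z$, the line bundle with constant multiplier $q$ is trivialized by the coordinate of $\Gm$. So the kernel of this weak isogeny contains $q$, and likewise $q'$. If $q$ and $q'$ are multiplicatively independent, the kernel contains a unit of infinite order. It is then not discrete in $C^\times$, and $\P^2_\et$ is not separated.
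\end{example}

The hypothesis that $X$ is defined over a finite extension of $\Q_p$ was used for the structure of motives over $\overline{\mathbf F}_p$ and for the comparison theorem. Theorem \ref{unif} does not need it.

\begin{question}
Does Theorem \ref{main}, without the conditions on the size of $\Lambda$ and $N$, hold for smooth proper rigid spaces over every complete algebraically closed extension of $\Q_p$?
\end{question}

\section{Appendix: Chern classes and period sheaves}

Let $Y$ be the base change to $C$ of a smooth proper rigid space $Y_K$ over $K$. Scholze's comparison isomorphism \cite[Cor.~1.8, Th.~7.11]{Hodge}
\[ H^*_\et(Y,\Q_p)\otimes B_\dR\simeq H^*_\dR(Y_K)\otimes_KB_\dR \]
is induced by the morphisms of sheaves of differential graded algebras
\[ \mathbb B_\dR\to\O\mathbb B_\dR\otimes\Omega^\bullet\leftarrow\Omega^\bullet \]
on the pro-\'etale site of $Y_K$. It is therefore compatible with pullbacks, with products, and with the maps from $H^*_\et(Y,\Q)$.

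By the description of stalks in \S\ref{red}, the sheaf $\Gb$ on $Y$ is the pullback of the same sheaf on $Y_K$. So each class in $H^n(Y,\Gb)$ is defined over a finite extension of $K$, and so is its de Rham Chern class.

\begin{proposition}\label{chern}
Let $c\in H^n(Y,\Gb)$. The comparison isomorphism sends $\partial c\in H^{n+1}_\et(Y,\Q_p)\otimes\U(C)$ to $\pm c_1^\dR(c)$.
\end{proposition}
\begin{proof}
Enlarge $K$ so that $c$ is defined over it, and work on the pro-\'etale site of $Y_K$. Write $\O$ for the uncompleted structure sheaf, $\widehat\O$ for its completion and $\O^\flat$ for the tilt. We have $\widetilde{\mathbf G}_m=\O^{\flat\times}$ and $\U=1+\O^{\flat\circ\circ}$, and $\U$ maps to $\mathbb B_\dR^+$ by $v\mapsto\log[v]$.

Let $\mathcal Q$ be the sheaf of pairs $(f,g)\in\O^\times\times\O^{\flat\times}$ with $f/g^\sharp\in1+\widehat\O^{\circ\circ}$, and consider the complex
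\[ \mathcal A=\big[(1+\O^{\circ\circ})\times\U\to\mathcal Q\big] \]
in degrees $-1$ and $0$. Its projections to $[1+\O^{\circ\circ}\to\O^\times]$ and to $[\U\to\O^{\flat\times}]$ are quasi-isomorphisms. So $\mathcal A_\Q$ is a resolution of $\Gb$.

The maps $c_1^\dR$ and $\partial$ give two morphisms $\mathcal A\to\O\mathbb B_\dR\otimes\Omega^\bullet[1]$. Up to the signs coming from the shift, they are
\[ (u,v)\mapsto\log u,\quad (f,g)\mapsto d\log f\qquad\text{and}\qquad (u,v)\mapsto\log[v],\quad (f,g)\mapsto0. \]
We claim that $h(f,g)=\log(f/[g])\in\O\mathbb B_\dR^+$ is a homotopy between them.

To see that $h$ is defined, work on an affinoid perfectoid lying over a toric tower. There $\O\mathbb B_\dR^+=\mathbb B_\dR^+[[X_1,\dots,X_d]]$ by \cite[Prop.~6.10]{Hodge}. Its quotients by the steps of the filtration are Banach algebras which are nilpotent thickenings of $\widehat\O$. The element $f/[g]-1$ is topologically nilpotent in $\widehat\O$, hence in each of these quotients. So the logarithm converges.

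The connection and the maps from $\O$ and $\mathbb B_\dR^+$ are continuous, and $[g]$ is horizontal. Hence $h(u,v)=\log u-\log[v]$ and $\nabla h(f,g)=d\log f$, which proves the claim.
\end{proof}

\end{document}
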